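\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Epi}{Epi}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Strong approximation for mapping class groups of punctured spheres}
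\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the orbits of the pure mapping class group of a punctured sphere on the surjections from its fundamental group onto a finite perfect group $G$ whose quotient by the solvable radical is a product of simple groups. If every peripheral class generates $G$, the lifting invariant separates the orbits once the number of punctures exceeds a bound that depends only on the number of generators of $G$ and on the ranks of its simple quotients. The bound is independent of the order and of the composition length of $G$.

It follows that, for spheres with enough punctures, relative $\SL_k$-character varieties satisfy strong approximation modulo all integers prime to $6$ simultaneously. We also show that Hurwitz spaces of simple groups of bounded rank have alternating or symmetric monodromy, and that the homology of the covers contains no non-trivial finite orbit.
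\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results and overview}
The aim of this paper is to determine the mapping class group orbits on character varieties of punctured spheres over finite rings, and with them the adelic closures of orbits. Bronstein and Maret \cite{BM} completed the classification of finite orbits for $\SL_2\mathbb C$. In particular, Zariski dense finite orbits have at most six non-central punctures. A finite orbit reduces modulo primes to orbits of bounded size, so it obstructs transitivity. In the programme of Bourgain--Gamburd--Sarnak \cite{BGS}, classifying finite orbits is the first step towards \emph{strong approximation}, that is, transitivity modulo every integer. We prove strong approximation in every rank for spheres with enough punctures. It is a special case of a theorem about finite groups.

Let $\Sigma$ be a sphere with $n$ punctures and write $\pi_1\Sigma=\gen{c_1,\dots,c_n\mid c_1\cdots c_n=1}$. Given conjugacy classes $C=(C_1,\dots,C_n)$ of a group $G$, let $\Epi_C(\Sigma,G)$ be the set of conjugacy classes of surjections $\rho\colon\pi_1\Sigma\to G$ with $\rho(c_i)\in C_i$. The pure mapping class group $\PMod(\Sigma)$ acts on this set. We call an element of $G$, or its class, \emph{admissible} if the class generates $G$.

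Suppose that $G$ is finite and perfect, with universal central extension $\widetilde G$. Choose classes $\widetilde C_i\subset\widetilde G$ above the $C_i$. Lifting each $\rho(c_i)$ to $\widetilde C_i$ and multiplying gives an element of $H_2(G)=\ker(\widetilde G\to G)$. It is well defined in the quotient $H_2(G,C)$ of $H_2(G)$ by all $z$ such that $z\widetilde C_i=\widetilde C_i$ for some $i$. This is the \emph{lifting invariant} of $\rho$. It is constant on orbits.

The \emph{rank} of a finite simple group of Lie type is the rank of the ambient algebraic group. For the other non-abelian finite simple groups, we let the rank be the order. Denote by $\G(d,r)$ the class of finite perfect groups that are generated by $d$ elements and whose quotient by the solvable radical is a direct product of simple groups of rank at most $r$.

\begin{thmx}[Theorem~\ref{thm:main}]\label{A}
There is a number $N(d,r)$ with the following property. If $n\geq N(d,r)$, $G\in\G(d,r)$ and $C_1,\dots,C_n$ are admissible classes of $G$, then the lifting invariant is a bijection from the set of $\PMod(\Sigma)$-orbits in $\Epi_C(\Sigma,G)$ to $H_2(G,C)$.
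\end{thmx}

The solvable radical is arbitrary, the number of simple quotients is unbounded, and the classes may all be different. This uniformity lets us pass to profinite limits. For a profinite target, $\Epi_C$ refers to representations with dense image.

\begin{thmx}[Section~\ref{sec:sa}]\label{B}
Let $k\geq2$ and let $n$ be large in terms of $k$.
\begin{enumerate}
\item For every $M$ prime to $6$ and all classes $C_i\subset\SL_k(\Z/M)$ that are non-scalar modulo each prime factor of $M$, the group $\PMod(\Sigma)$ acts transitively on $\Epi_C(\Sigma,\SL_k(\Z/M))$.
\item Let $\rho\colon\pi_1\Sigma\to\SL_k\Z$ be Zariski dense, with no scalar peripheral monodromy. There is a finite set of primes $P$ such that the orbit of $[\rho]$ is dense in $\prod_{p\notin P}\Epi_C(\Sigma,\SL_k\Z_p)$, where $C_i$ is the class of $\rho(c_i)$.
\item Let $k\geq3$, let $R$ be a commutative ring generated by $t$ elements, and let $n$ be large in terms of $k$ and $t$. For every ideal $I$ of finite index and all classes that are non-scalar modulo each maximal ideal containing $I$, the lifting invariant classifies the orbits in $\Epi_C(\Sigma,\SL_k(R/I))$.
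\end{enumerate}
\end{thmx}

For simple groups we determine the permutation group induced on an orbit, up to index two. An \emph{$S$-cover} is a normal subgroup of $\pi_1\Sigma$ with quotient isomorphic to $S$ that contains no $c_i$.

\begin{thmx}[Theorem~\ref{thm:alt}]\label{C}
Let $n$ be large in terms of $r$. Let $Y_1,\dots,Y_j$ be any number of distinct $\PMod(\Sigma)$-orbits of covers whose groups are simple of rank at most $r$. Then the image of $\PMod(\Sigma)$ in $\prod_i\operatorname{Sym}(Y_i)$ contains $\prod_i\Alt(Y_i)$.
\end{thmx}

The last result returns to finite orbits in characteristic zero. It concerns affine representations with finite linear part, and its bound does not depend on the dimension.

\begin{thmx}[Section~\ref{sec:hom}]\label{D}
Let $n$ be large in terms of $d$ and $r$. Let $\rho\colon\pi_1\Sigma\to G\in\G(d,r)$ be a surjection with admissible peripheral monodromies, and let $V$ be a non-trivial irreducible complex representation of $G$. Then no line in $H^1(\pi_1\Sigma,V)$ has a finite orbit under the pure braids that fix $\rho$. In particular, no non-zero rational homology class of the closed branched cover defined by $\rho$ has a finite orbit.
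\end{thmx}

We do not compute $N(d,r)$, and our method says nothing about spheres with few punctures. Nor do we treat groups that permute some of their non-abelian composition factors.

\subsection{Ideas of the proofs}
The central objects are simple closed curves with trivial monodromy, which we call \emph{closed words}. The disc bounded by such a curve can be pushed around the surface, so its monodromy can be conjugated freely. The classical way to find these curves is the pigeonhole principle, which needs a number of punctures that grows with $|G|$.

For a simple group we argue differently. Let $t$ be the largest order of the monodromy of a curve. Twisting along that curve produces many disjoint discs, each carrying at least $t^\alpha$ different monodromies. Products of these sets cannot grow too much, because $t$ is maximal. The product theorem then forces them to fill a coset of a subgroup, and this yields a closed word. The idea of increasing the order by twisting comes from \cite{BGS}. The use of Larsen--Pink's theorem follows Avni--Garion \cite{AG}.

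Closed words imply transitivity. We define \emph{virtual moves}, which conjugate the monodromy inside one disc only. They are well defined on a suitable set of equivalence classes, and they satisfy the relations of the non-abelian tensor product of Brown--Loday \cite{BL}. Hence they generate a perfect central extension of $G$.

The main difficulty is that a chief series of $G$ can be arbitrarily long, so no punctures may be lost at any step. For products of simple groups we use alternating monodromy, obtained from transitivity for sixth powers as in \cite{DT,RV}. Its use for composite moduli follows \cite{MP}. For an abelian chief factor, we correct the monodromy everywhere outside a small window. Virtual moves then transfer the remaining error to a fixed set of punctures, where it is absorbed by a counting argument in the spirit of Nikolov--Segal \cite{NS}.

\subsection{Motivations and related works}

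\subsubsection{Finite orbits}
The classification for $\SL_2\mathbb C$ includes the work of Lisovyy--Tykhyy \cite{LT}, Lam--Landesman--Litt \cite{LLL} and Bronstein--Maret \cite{BM}. Cousin--Moussard \cite{CM} treated affine representations of dimension one. Landesman--Litt \cite{LL} excluded finite orbits in twisted cohomology when the genus exceeds the dimension of the coefficients. Theorem~\ref{D} is a statement of this kind in genus zero, with no condition on the dimension.

\subsubsection{Strong approximation}
Theorem~\ref{B} is a non-linear analogue of the theorem of Matthews--Vaserstein--Weisfeiler \cite{MVW}. For the Markoff surface, transitivity modulo large primes is due to Bourgain--Gamburd--Sarnak and Chen \cite{BGS,Ch1}. Meiri--Puder \cite{MP} studied alternating monodromy and square-free moduli. Recent work deals with generalized Markoff surfaces \cite{Ch2} and with the four-punctured sphere \cite{KN}. These results concern two-dimensional character varieties for $\SL_2$.

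\subsubsection{Hurwitz spaces}
The orbits in Theorem~\ref{A} are the components of a Hurwitz space. The Conway--Parker theorem classifies them when every class is repeated a number of times that is large in terms of $G$ \cite{FV,Wo}. Roberts--Venkatesh \cite{RV} obtained alternating monodromy in the same regime. For automorphism groups of free groups acting on generating tuples of simple groups, a bound depending only on the rank is due to Avni--Garion \cite{AG}.

\subsection{Structure of the paper}
Section~\ref{sec:back} fixes the language and states the results we quote. Closed words are constructed for simple groups in Section~\ref{sec:simple}. Section~\ref{sec:virtual} shows how they lead to transitivity. We treat products of simple groups and prove Theorem~\ref{C} in Section~\ref{sec:prod}. Section~\ref{sec:rad} deals with the solvable radical. The remaining theorems are deduced in Section~\ref{sec:proofs}.

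\section{Background}\label{sec:back}

\subsection{Words}
Let $G$ be a finite group and write $x^g=g^{-1}xg$. An \emph{alphabet} is a right $G$-set with an equivariant map $\partial$ to $G$. Its elements are \emph{letters}, and $\partial p$ is the \emph{value} of $p$. The basic example is the disjoint union $C_1\sqcup\dots\sqcup C_n$.

A \emph{word} $W=p_1\cdots p_k$ has length $|W|=k$, value $\partial W=\partial p_1\cdots\partial p_k$ and conjugates $W^g=p_1^g\cdots p_k^g$. Its \emph{type} is the sequence of $G$-orbits of its letters. We write $\gen W$ for the subgroup generated by the $\partial p_i$. The word is \emph{generating} if $\gen W=G$, and \emph{closed} if $\partial W=1$. A \emph{block} is a subword of consecutive letters.

Equivalence of words is generated by the moves
\[
pq\sim q\,p^{\partial q},\qquad p\sim p^{\partial p}.
\]
They preserve $\partial W$ and $\gen W$. In the basic example the second move is trivial and the first is the Hurwitz move. So two words of type $(C_1,\dots,C_n)$ are equivalent exactly when they differ by a pure braid. By induction on length, all words satisfy
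\begin{equation}\label{eq:moves}
XY\sim Y X^{\partial Y}\sim Y^{(\partial X)^{-1}}X,\qquad X\sim X^{\partial X}.
\end{equation}
We use the following consequences without comment.
\begin{itemize}
\item Adjacent blocks can be swapped, keeping either one unchanged and conjugating the other. In particular, disjoint blocks can be brought to the front unchanged.
\item Words can themselves be used as letters.
\item If $A\lhd G$, the $A$-orbits of letters form an alphabet for $G/A$. This defines the \emph{reduction} of a word modulo $A$. Every equivalence of reductions lifts.
\end{itemize}

Let $L(W)$ be the set of values $\partial B$ for all decompositions $W\sim BX$, with $B$ possibly empty. It contains $1$ and the value of every letter, and it lies in $\gen W$. If $W\sim BX$ and $W'\sim B'X'$, then $WW'\sim BB'X^{\partial B'}X'$. Hence $L(W)L(W')\subset L(WW')$.

From now on $G$ is perfect, and \emph{all letters have admissible values}. This means that they are non-trivial in every simple quotient. We write $Z(G)$ for the centre, and recall that a word generates $G$ as soon as it generates $G/Z(G)$.

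\subsection{Closed words}
The first lemma is classical \cite{FV}.

\begin{lem}\label{lem:closed}
A closed block can be moved anywhere without changing any letter. It can also be conjugated by any element of the group generated by the other letters.
\end{lem}
\begin{proof}
If $\partial U=1$, then \eqref{eq:moves} gives $UX\sim XU$. It also gives $Up\sim pU^{\partial p}\sim U^{\partial p}p$ for every letter $p$.
\end{proof}

\begin{defn}
We say that $G$ satisfies
\begin{itemize}
\item $\Cov_\kappa$ if, for every type of length at least $\kappa$ and every $b\in G$, there is a generating word of this type with value $b$;
\item $\Cl_m$ if every generating word of length at least $m$ is equivalent to $UX$, where $U$ is closed, $1\leq|U|\leq m$, and $X$ is generating.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:ample}
Assume that $G$ satisfies $\Cov_\kappa$.
\begin{enumerate}
\item Let $W=U_1\cdots U_{j\kappa}X$, where $X$ is generating and the $U_i$ are non-empty with central values. For all $\beta_1,\dots,\beta_j\in G$, we have $W\sim B_1\cdots B_jY$ with $\partial B_i=\beta_i$ and $Y$ generating.
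\item If $G/Z(G)$ satisfies $\Cl_m$, then every generating word of length at least $(2\kappa+1)m$ is equivalent to a word as in \textup{(1)} with $j=2$. It is also equivalent to $ZX$, with $Z$ and $X$ generating and $|Z|\leq\kappa m$.
\end{enumerate}
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:closed} modulo the centre. It lets us replace the value of the first letter of each $U_i$ by any conjugate, without changing the values in $X$. By $\Cov_\kappa$, each group of $\kappa$ such letters can be made generating, with prescribed product. Bringing these letters to the front proves (1). For (2), apply $\Cl_m$ repeatedly and take $Z=U_1\cdots U_\kappa$, conjugated as above.
\end{proof}

A word is \emph{ample} if it is equivalent to a word as in (1) with $j=2$.

\subsection{Results on finite groups}
A quantity is \emph{bounded} if it is bounded in terms of $r$, and of $d$ when $d$ is present. A word is \emph{long} if its length exceeds a suitable bounded number. We use freely that finite simple groups are generated by two elements.

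\begin{fact}[\cite{GS}]\label{fact:cov}
There is a bounded $\kappa_0$ such that, in a quasi-simple group whose simple quotient has rank at most $r$, the product of any $\kappa_0$ non-central conjugacy classes is the whole group.
\end{fact}

The finitely many groups not covered by \cite{GS} only affect the constant. Now let $G$ be a perfect central extension of a product of simple groups of rank at most $r$. Working factor by factor in $\widetilde G$, we see that any $\kappa_0$ admissible classes have product $G$. So if $G$ is generated by $d$ elements, it satisfies $\Cov_{(d+1)\kappa_0}$.

\begin{fact}[\cite{PS,BGT,NP}]\label{fact:growth}
There are $\varepsilon,\delta>0$, depending only on $r$, such that the following holds in every simple group $H$ of Lie type and rank at most $r$. Every generating set $F$ satisfies $F^3=H$ or $|F^3|\geq\varepsilon|F|^{1+\varepsilon}$. Any three subsets of size at least $|H|^{1-\delta}$ have product $H$.
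\end{fact}

\begin{fact}[{\cite[Theorems~0.5 and~0.6]{LP}, \cite[Section~5]{BGGT}}]\label{fact:LP}
There are bounded numbers $\iota$ and $M_0$ with the following property. Every adjoint simple algebraic group $\mathbf G$ of rank at most $r$ over $\overline{\mathbb F}_p$ has a representation $V$ of bounded dimension, with a non-trivial composition factor, such that:
\begin{enumerate}
\item If a finite subgroup $H$ has the same linear span in $\End V$ as $\mathbf G$, then $[\mathbf G^F,\mathbf G^F]\leq H\leq\mathbf G^F$ for some Frobenius map $F$. The group $[\mathbf G^F,\mathbf G^F]$ is simple and has index at most $\iota$ in $\mathbf G^F$.
\item Every group $[\mathbf G^F,\mathbf G^F]$ of order at least $M_0$ has the same span as $\mathbf G$.
\end{enumerate}
\end{fact}

Part (1) is the theorem of Larsen--Pink. Part (2) follows from the Schwartz--Zippel estimate for groups of Lie type, applied to the matrix coefficients of $V$.

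\begin{fact}[{\cite[Theorem~1.1]{NS}}]\label{fact:NS}
Let $G$ be a finite perfect group generated by $d$ elements. If $y_1,\dots,y_t$ generate $G$ modulo its solvable radical, then $G$ is generated by a number of conjugates of the $y_i$ that is bounded in terms of $d$ and $t$.
\end{fact}

By Facts~\ref{fact:cov} and~\ref{fact:NS}, there is a bounded $f$ such that every $G\in\G(d,r)$ is generated by $f$ conjugates of any admissible element $g$. If $A$ is a non-trivial irreducible finite $G$-module, then $A$ is the sum of $f$ translates of $[A,g]$. Therefore
\begin{equation}\label{eq:support}
|[A,g]|\geq|A|^{1/f}.
\end{equation}

\section{Closed words in simple groups}\label{sec:simple}

\subsection{Overview}
In this section $S$ is a simple group of rank at most $r$. We prove that it satisfies $\Cl_m$ for a bounded $m$. Blocks of a generating word may generate subfield subgroups, so we work with a wider family of subgroups.

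Fix a bounded number $M>\max(M_0,\iota)$, which will be specified in the proof of Proposition~\ref{prop:simple}. Suppose first that $S$ is of Lie type and $|S|\geq M$, and take $\mathbf G\supset S$ and $V$ as in Fact~\ref{fact:LP}. A subgroup of $S$ is \emph{large} if it has the same span as $\mathbf G$ and its socle has order at least $M$. Let $\F$ consist of the subgroups of order less than $\iota M$ and the intersections of $S$ with subalgebras of $\End V$. In the finitely many other cases, only $S$ is large and $\F$ consists of all subgroups.

The family $\F$ is stable under conjugation and intersection, and its chains have length at most a bounded number $D$. The \emph{closure} of a subgroup is the least member of $\F$ containing it. Fact~\ref{fact:LP} gives three properties.
\begin{enumerate}
\item[(L1)] The group $S$ is large. Conjugates and overgroups of large subgroups are large, and an inclusion of large subgroups induces an inclusion of socles.
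\item[(L2)] The socle of a large subgroup $H$ is simple and large, has index at most $\iota$, and lies in every non-trivial normal subgroup of $H$.
\item[(L3)] If the closure of $H$ contains a large subgroup, then $H$ is large.
\end{enumerate}
For (L2), note that the socle acts absolutely irreducibly on a non-trivial composition factor of $V$, so it has trivial centralizer in $S$. For (L3), either $H$ is its own closure, or $|H|\geq\iota M$ and $H$ has the same span as its closure. A word $W$ is \emph{large} if $\gen W$ is.

\subsection{Spreading}
The next lemma holds in any finite group.

\begin{lem}\label{lem:spread}
Let $W$ be a word and let $\F$ be a family of subgroups of $\gen W$ that contains $\gen W$ and is stable under conjugation and intersection. Suppose that $W$ contains sufficiently many disjoint blocks, in terms of $D$ and $k$, and that every chain in $\F$ starting at the closure of one of them has length at most $D$. Then $W\sim Z_1\cdots Z_kX$, where each $Z_i$ is a concatenation of at most $2^D$ conjugates of the given blocks, and all $Z_i$ have the same closure, which is normal in $\gen W$.
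\end{lem}
\begin{proof}
The \emph{depth} of a block is the largest length of a chain starting at its closure. We show that $2k^2$ disjoint blocks of depth at most $e$ yield either $k$ blocks with the same normal closure, or $k$ blocks of depth at most $e-1$, each made of conjugates of two old ones. The lemma follows by applying this at most $D+1$ times.

Bring the blocks to the front and divide them into $k$ runs of $2k$ blocks. If each run contains two adjacent blocks with different closures, merge them. Otherwise some run $Z_1\cdots Z_{2k}$ has constant closure $N$, and we are done if $N$ is normal. If it is not, bring the run to the front. Some later letter $p$ has a value $x$ that does not normalize $N$. Bring $p$ next to the run and use
\[
Z_1\cdots Z_{2k}\,p\sim Z_1\cdots Z_k\,p\,Z_{k+1}^x\cdots Z_{2k}^x.
\]
Move $p$ past the last $k$ blocks, keeping them unchanged. Then interleave the two halves, keeping $Z_1,\dots,Z_k$ unchanged. Each of these is now followed by a block with closure $N^{xy}\neq N$, where $y\in N$. Merge these pairs.
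\end{proof}

Let $T$ be a large word. Apply the lemma to the letters of $T$ and to the intersections of $\gen T$ with members of $\F$. By (L2) and (L3), we obtain the following.

\begin{cor}\label{cor:spread}
Every large word whose length is sufficiently large in terms of $r$ and $k$ is equivalent to $Z_1\cdots Z_kX$, where the $Z_i$ are large and $|Z_i|\leq2^D$.
\end{cor}

\subsection{Growth}

\begin{prop}\label{prop:simple}
There is a bounded $m$ such that every large word $T$ with $|T|\geq m$ is equivalent to $UX$, where $U$ is closed and large, $|U|\leq m$, and $\gen X=\gen T$. In particular $S$ satisfies $\Cl_m$.
\end{prop}
\begin{proof}
If $Z_1,Z_2,\dots$ are large, the sets $L(Z_1)\cdots L(Z_i)$ increase strictly until one of them is stable under right multiplication by a large subgroup. This settles the finitely many exceptional cases. Indeed, take $|S|+2$ generating blocks from Corollary~\ref{cor:spread}. Then $L(Z_2\cdots Z_{|S|+1})=S$ contains $(\partial Z_1)^{-1}$, and the last block is not needed.

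Assume now that $S$ is of Lie type with $|S|\geq M$. Let $V_0$ be a non-trivial composition factor of $V$, of dimension $v$. Traces will refer to $V_0$. The group $S$ embeds in $\operatorname{PGL}(V_0)$, and every large subgroup spans $\End V_0$. Call a block \emph{wide} if it is a concatenation of $v^2$ large blocks of length at most $2^D$. The argument above, applied to linear spans, shows that $L(Z)$ spans $\End V_0$ when $Z$ is wide. Note also that elements of order at most $t$ have at most $t^{v+1}$ different traces. Set
\[
\omega=(v+1)v^2,\quad\gamma=\frac1{2(v+1)v^4},\quad\alpha=\frac\gamma{v^2},\quad k=2\iota(\iota+1),\quad\eta=\frac{\alpha\min(\varepsilon,\delta)}{2(12\iota+1)}.
\]
Let $K=(3k+2)^J$, where $J=\lfloor\omega/\eta\rfloor+1$. None of these numbers depends on $M$.

\smallskip\noindent\emph{Step 1: an upper bound.}
Choose a bounded $n_1$ such that every large word of length at least $n_1$ is equivalent to one with $2K+1$ disjoint wide blocks. Let $t$ be the largest order of $\partial P$ over all decompositions $T\sim PQ$ with $P$ and $Q$ large of length at least $n_1$. We claim that
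\begin{equation}\label{eq:upper}
|L(Z)|\leq t^\omega\quad\text{whenever $T\sim ZY$ with $Y$ large and long.}
\end{equation}
Write $Y\sim WPQ$, with $W$ wide and with $P,Q$ large of length at least $n_1$. For $s\in L(Z)$ and $w\in L(W)$ we have $T\sim(BB'P)Q'$, where $\partial B=s$, $\partial B'=w$, and $Q'$ ends with $Q$. So $sw\,\partial P$ has order at most $t$. As $w$ runs over a basis of $\End V_0$, the $v^2$ traces of these elements determine $s$. This proves \eqref{eq:upper}.

Taking for $Z$ a concatenation of $M$ large blocks gives $t^\omega\geq M$. We choose $M$ so that $t$ is large enough for the estimates in Steps 2 and 3.

\smallskip\noindent\emph{Step 2: many blocks with many values.}
Choose $T\sim PQ$ with $b=\partial P$ of order $t$. Write
\[
P\sim P^\flat(W_K'W_K)\cdots(W_1'W_1),\qquad Q\sim Q_1\cdots Q_KQ^\flat,
\]
where $W_i',W_i,Q_i$ are wide and $Q^\flat$ is large. Choose bases of $\End V_0$ inside $L(W_i)$ and $L(Q_i)$. For $w$ and $x$ in these bases, put $e_{w,x}(j)=(\partial W_i'\,w)^{b^j}x$.

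For fixed $i$, the $v^4$ traces $\Tr e_{w,x}(j)$ determine the action of $b^j$ on $\End V_0$ by conjugation. Hence they determine $j\in\Z/t$. So there are at most $t^{\gamma(v+1)v^4}=t^{1/2}$ values of $j$ for which all $e_{w,x}(j)$ have order at most $t^\gamma$. Since $t>K^2$, we can fix a $j$ that is not of this kind for any $i$.

Put $E_i=(W_i'W_i)^{b^j}Q_i$. Then $E_i\sim BX$, where $B$ begins with $(W_i')^{b^j}$ and $e=\partial B$ has order greater than $t^\gamma$. As $B\sim B^{e^h}$, the set $L(E_i)$ contains $y^{e^h}$ for every letter value $y$ of $B$ and every $h$. At most $v^2$ of these values $y$ generate the algebra $\End V_0$, and their conjugates determine $e^h$. Thus
\[
|L(E_i)|\geq t^\alpha.
\]
Now $T\sim P^{b^j}Q$, and $E_1$ is a block in the middle of this word. Move it to the front, conjugating it and nothing else. Then $E_2$ becomes a block, and we continue. After replacing the $E_i$ by conjugates, we obtain $T\sim E_1\cdots E_KY$ with $Y$ large and long.

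\smallskip\noindent\emph{Step 3: saturation.}
For an interval $I\subset\{1,\dots,K\}$, let $A_I=\prod_{i\in I}L(E_i)$. Then $t^\alpha\leq|A_I|\leq t^\omega$ by \eqref{eq:upper}. Put $\Lambda=t^\eta$ and subdivide $\{1,\dots,K\}$ repeatedly into $3k+2$ equal parts. Since $\Lambda^J>t^\omega$, we meet an interval $I$ all of whose parts $I'$ satisfy $|A_{I'}|\geq|A_I|/\Lambda$.

Let $X$ and $Y$ now denote the sets attached to the first and last parts, and let $A$ be the product of the $3k$ middle ones. Put $\mu=|XAY|$ and $F=AA^{-1}$. Ruzsa's triangle inequality $|P|\,|QR|\leq|QP|\,|P^{-1}R|$ for subsets of a group gives
\[
|XF^{j+1}X^{-1}|\leq|XF^jAY|\,\frac{\mu}{|Y|},\qquad|XF^{j+1}AY|\leq|XF^{j+1}X^{-1}|\,\frac\mu{|X|}.
\]
Hence $|F^j|\leq\Lambda^{2j}\mu$ for all $j$.

The group $H=\gen A$ is large. Let $H_0$ be its socle. The set $F$ is symmetric and contains $1$ and $A$. By Schreier's lemma, $F_0=F^{2\iota}\cap H_0$ generates $H_0$. Moreover
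\[
|F_0|\geq|A|/\iota\geq\max(t^\alpha,\mu/\Lambda)/\iota,\qquad|F_0^3|\leq\Lambda^{12\iota}\mu\leq\iota\Lambda^{12\iota+1}|F_0|.
\]
By the choice of $\eta$ and Fact~\ref{fact:growth}, we must have $F_0^3=H_0$ when $t$ is large. So $|H_0|\leq\Lambda^{12\iota}\mu$. Each of the $3k$ middle sets therefore meets some coset of $H_0$ in at least $|H_0|/(\iota\Lambda^{12\iota+1})\geq|H_0|^{1-\delta}$ elements. By Fact~\ref{fact:growth} again, the product of three consecutive ones contains a coset of $H_0$.

We have found consecutive blocks $Y_1,\dots,Y_k$ of bounded length, with $\gen{Y_i}\leq H$, such that each $L(Y_i)$ contains a coset of $H_0$. In particular $\gen{Y_i}\geq H_0$.

\smallskip\noindent\emph{Step 4: a closed word.}
Divide the $Y_i$ into $\iota+1$ groups of $2\iota$ consecutive blocks. Since $[H:H_0]\leq\iota$, the values of one group lie in the subgroup generated by the earlier groups. So the letters outside that group generate $\gen T$.

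Inside that group, each of the $\iota$ sets $\partial Y_{2i-1}\cdot L(Y_{2i})$ contains a coset of $H_0$. By the pigeonhole principle, the product of some consecutive ones among them contains $1$. This gives a closed block $U$ that contains some $Y_{2i-1}$, using moves inside the group only. Bring $U$ to the front by Lemma~\ref{lem:closed}.
\end{proof}

\begin{cor}\label{cor:socle}
Every long large word $T$ is equivalent to $ZX$, where $Z$ has bounded length and $\gen Z$ contains the socle $H_0$ of $\gen T$.
\end{cor}
\begin{proof}
Iterating the proposition gives $T\sim U_1\cdots U_{2\kappa_0}X$, with $U_i$ closed and large and $\gen X=\gen T$. Each $\gen{U_i}$ contains a non-trivial element of $H_0$. By Fact~\ref{fact:cov}, suitable $H_0$-conjugates of these elements generate $H_0$. Conjugate the $U_i$ accordingly, using Lemma~\ref{lem:closed}.
\end{proof}

\section{From closed words to transitivity}\label{sec:virtual}

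\subsection{Overview}
We construct a group that acts on words by conjugating one block at a time. It is used twice: in Proposition~\ref{prop:criterion} with $A=G$, and in Section~\ref{sec:rad} with $A$ abelian.

Let $A\lhd G$. Let $\W$ be a set of generating words, stable under equivalence and under conjugation by $G$, such that:
\begin{enumerate}
\item[(W1)] for all $P\in\W$ and $\beta_1,\beta_2\in G$, we have $P\sim B_1B_2X$ with $\partial B_i=\beta_i$ and $X$ generating;
\item[(W2)] if $BX\in\W$, $X$ is generating and $s\in A$, then $B^sX\in\W$.
\end{enumerate}
Let $\Omega$ be the set of triples in $\W^3$, modulo the following operation: replace two adjacent entries by two words of $\W$ with an equivalent concatenation. The word $P_1P_2P_3$ is determined up to equivalence by the class $x=[P_1,P_2,P_3]$. We write $\partial x$ for its value.

\subsection{Virtual moves}
For $u=(s,\beta)\in A\times G$, put $u^g=(s^g,\beta^g)$ and $\theta(u)=\beta^s\beta^{-1}\in A$.

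\begin{prop}\label{prop:virtual}
There are permutations $M_u=M_{s,\beta}$ of $\Omega$ with the following property. Suppose that an entry of a triple representing $x$ is $YBY'$, with $YY'$ generating. Let $y$ be the value of all the letters of the triple that precede $B$. Then replacing $B$ by $B^s$ gives $M_{(s,\partial B)^{y^{-1}}}\,x$. Moreover $\partial(M_ux)=\theta(u)\,\partial x$, and
\begin{align}
M_{s,\beta^t}M_{t,\beta}&=M_{ts,\beta},\tag{R1}\\
M_{s,\gamma\beta}&=M_{s,\beta}\,M_{s^{\beta^{-1}},\gamma},\tag{R2}\\
M_uM_vM_u^{-1}&=M_{v^{\theta(u)^{-1}}}.\tag{R3}
\end{align}
\end{prop}
\begin{proof}
Since $YB\sim B^{(\partial Y)^{-1}}Y$, it suffices to consider blocks at the start of an entry. Fix $(s,\beta)$ and a triple. Let $y$ be the value of the entries before $P_j$. A \emph{choice} at $P_j$ is a decomposition $P_j\sim BX$ with $\partial B=\beta^y$ and $X$ generating. Its \emph{result} is the triple in which $P_j$ is replaced by $B^{s^y}X$. The choice is \emph{special} if $X\sim B''Y$ with $\partial B''=(\partial B)^{-1}$ and $Y$ generating. Special choices exist by (W1).

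We claim that choices at adjacent entries have the same result in $\Omega$ if one of them is special. After replacing $(s,\beta)$ by $(s,\beta)^y$, the two choices are $P_j\sim BX$ and $P_{j+1}\sim B_2X_2$, with $\partial B=\beta$ and $\partial B_2=\beta^g$, where $g=\partial P_j$. Put $B'=B_2^{g^{-1}}$, which has value $\beta$. By \eqref{eq:moves},
\[
B^sX\,B_2X_2\sim B^sB'XX_2,\qquad BX\,B_2^{s^g}X_2\sim(B')^sBXX_2.
\]
As one choice is special, $XX_2\sim B''Y$ with $\partial B''=\beta^{-1}$ and $Y$ generating. The words $B'B''$ and $B''B$ are closed. By Lemma~\ref{lem:closed} and \eqref{eq:moves},
\[
B^sB'B''Y\sim B^s(B'B'')^sY\sim(B')^s(B''B)^sY\sim(B')^sB''BY\sim(B')^sBB''Y.
\]
This proves the claim. It follows that all choices at all three entries have the same result.

An operation defining $\Omega$ leaves the first or the third entry unchanged, together with the value of the entries before it. So it commutes with a choice made at that entry. Hence $M_{s,\beta}$ is well defined on $\Omega$.

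Relation (R1) comes from conjugating the same block twice. It shows that $M_{s,\beta}$ is invertible. For (R2), write $P_1\sim B_1B_2X$ with values $\beta$ and $\gamma^\beta$, and conjugate first $B_2$ and then $B_1$. For (R3), perform $M_u$ at $P_1$ and $M_v$ at $P_2$. These two modifications commute, but the first one multiplies the value preceding $P_2$ by $\theta(u)$ on the left. So $M_uM_v=M_{v^{\theta(u)^{-1}}}M_u$.
\end{proof}

Let $E$ be the group generated by the $M_u$. The rule $\partial(ex)=\theta(e)\,\partial x$ defines a homomorphism $\theta\colon E\to A$ with image $[A,G]$. By (R3),
\begin{equation}\label{eq:crossed}
eM_ve^{-1}=M_{v^{\theta(e)^{-1}}}\qquad(e\in E).
\end{equation}
In particular, the kernel of $\theta$ is central.

\subsection{A criterion}

\begin{prop}\label{prop:criterion}
Let $G$ be a finite perfect group with $H_2(G)=0$. Assume that $G$ satisfies $\Cov_\kappa$ and that $G/Z(G)$ satisfies $\Cl_m$. Then any two generating words with the same type and the same value are equivalent, provided their length is large enough in terms of $\kappa$ and $m$.
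\end{prop}
\begin{proof}
Take $A=G$, and let $\W$ be the set of generating words of length at least $(2\kappa+1)m$. Property (W1) holds by Lemma~\ref{lem:ample}, and (W2) is clear.

Fix $\beta$ and let $\varphi(s)$ be the image of $M_{s,\beta}$ in the abelianization of $E$. There $M_{v^g}=M_v$ for all $g\in G$, by \eqref{eq:crossed}. So (R1) reads $\varphi(ts)=\varphi(tst^{-1})+\varphi(t)$. This says that $\varphi$ is a homomorphism, and it vanishes because $G$ is perfect. Thus $E$ is a perfect central extension of $G$, and $\theta$ is an isomorphism. Consequently, two points of $\Omega$ in the same $E$-orbit are equal if they have the same value.

It remains to write the given words $T$ and $T'$ as triples in the same $E$-orbit. By Lemma~\ref{lem:ample}, we may assume that $T$ contains three disjoint generating blocks $Z_j$ and that $T'$ contains $3\kappa m+3$, all of length at most $\kappa m$. Match the letters of the $Z_j$ with distinct letters of $T'$ in the same $G$-orbits. Three of the blocks of $T'$, say $Z_1',Z_2',Z_3'$, contain no matched letter. After reordering, we get $T\sim P_1P_2P_3$ and $T'\sim P_1'P_2'P_3'$ with
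\[
P_j=Z_jY_jR_j,\qquad P_j'=Y_j'Z_j'R_j'.
\]
Here the three pairs of corresponding blocks have equal types, and $R_j$ is long. Conjugate the letters of $Y_jR_j$ one at a time to turn it into $Z_j'R_j'$. Then turn $Z_j$ into $Y_j'$. A generating block is untouched at each step, so each step is a virtual move.
\end{proof}

\section{Products of simple groups}\label{sec:prod}

\subsection{Overview}
We first add simple factors one at a time, which increases the constant at each step. Six factors are enough to obtain alternating monodromy. That in turn handles any number of factors at once.

\subsection{Boundedly many factors}

\begin{lem}\label{lem:few}
A product of $j$ simple groups of rank at most $r$ satisfies $\Cl_m$, with $m$ depending only on $j$ and $r$.
\end{lem}
\begin{proof}
The case $j=1$ is Proposition~\ref{prop:simple}. Let $G=G'\times S$, where the lemma holds for $G'$, and let $T$ be a long generating word. In this proof, bounds may depend on $j$. By Lemma~\ref{lem:ample}, a long word that generates $G'$ splits into any bounded number of blocks generating $G'$. These can be taken all long, or all of bounded length with a remainder. The same holds for $S$.

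\emph{We have $T\sim YY'$, with $Y$ and $Y'$ long, $Y$ generating $G'$ and $Y'$ generating $S$.} Split $T$ into $D+2$ long blocks that generate $G'$. By (L3), some $D$ letters already generate a large subgroup of $S$. One of the blocks avoids them, and we move it to the front, keeping the other letters unchanged. So there is a decomposition $T\sim YY'$ into long words, with $Y$ generating $G'$ and $Y'$ large in $S$. Choose one for which the socle $H_0$ of the image of $\gen{Y'}$ in $S$ has maximal order.

Suppose that $H_0\neq S$. By Corollary~\ref{cor:socle}, we have $Y'\sim XZ$, where $Z$ has bounded length and its image in $S$ contains $H_0$. Split $YX\sim Y_1Y_2$ into two long blocks that generate $G'$. Some letter of $Y_1Y_2$ does not normalize $H_0$. After swapping the blocks if necessary, it lies in $Y_2$. The decomposition $T\sim Y_1(Y_2Z)$ then contradicts maximality.

\emph{We have $T\sim Z_1Z_2X$, with all three words generating $G$, the $Z_i$ of bounded length and $X$ long.} Split $Y$ and $Y'$ into many blocks of bounded length that generate $G'$ and $S$ respectively. Pair them from the middle, as in Step 2 above. Each resulting block surjects onto both factors. By Goursat's lemma it generates either $G$ or the graph of a surjection $G'\to S$. Such a graph is a maximal subgroup and is not normal. So Lemma~\ref{lem:spread}, with $\F$ the family of all subgroups and $D=1$, gives three generating blocks of bounded length.

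\emph{Conclusion.} By induction, $X\sim U_1\cdots U_KX'$, where $K$ is as large as we need and the $U_i$ are non-empty, of bounded length, and closed in $G'$. If some $U_i$ is closed in $S$, we are done. Otherwise regard each $U_i$ as one letter with a non-trivial value in $S$. The word $Z_2U_1\cdots U_K$ generates $S$. Apply Lemma~\ref{lem:spread} to it in $S$, with the letters $U_i$ as the given blocks. We obtain a long large word, of bounded length, whose letters are conjugates of the $U_i$. Proposition~\ref{prop:simple} extracts from it a non-empty block that is closed in $S$, and therefore in $G$. The generating block $Z_1$ has not been touched.
\end{proof}

\subsection{Alternating monodromy}
Let $F_n$ be the free group on $c_1,\dots,c_n$. The pure braid group $P_n$ acts on the normal subgroups of $F_n$ that contain no $c_i$ and have a simple quotient of rank at most $r$. Theorem~\ref{C} is the case of the next result in which the subgroups contain $c_1\cdots c_n$.

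\begin{thm}\label{thm:alt}
Let $n$ be large in terms of $d$ and $r$. An orbit $Y$ with quotient $S$ has at least $|S|^d+7$ elements. For distinct orbits $Y_1,\dots,Y_j$, the image of $P_n$ in $\prod_i\operatorname{Sym}(Y_i)$ contains $\prod_i\Alt(Y_i)$.
\end{thm}
\begin{proof}
Choose a surjection $F_n\to S$ with kernel in $Y$, and lift it to a word for $\widetilde S$. Say that a word \emph{belongs to $Y$} if it generates $\widetilde S$ and has the same type and value as this one. By Propositions~\ref{prop:simple} and~\ref{prop:criterion}, these words form a single $P_n$-orbit. So the kernels of the associated maps $F_n\to S$ are exactly the elements of $Y$.

By Fact~\ref{fact:cov}, we can prescribe the values of the first $d+4$ blocks of length $\kappa_0$ in such a word. Since $|\operatorname{Aut}S|\leq|S|^2$, we get $|Y|\geq|S|^{d+2}\geq|S|^d+7$.

Take at most six words that belong to given orbits and have distinct kernels. Together they form a generating word for the product of the corresponding groups $\widetilde S$. Its type and value depend only on the orbits. By Lemma~\ref{lem:few} and Proposition~\ref{prop:criterion}, $P_n$ is therefore $6$-transitive on $Y$, and transitive on $Y\times Y'$ for $Y\neq Y'$. A $6$-transitive group contains the alternating group, by the classification of finite simple groups \cite{Cam}. So $[P_n,P_n]$ maps onto each $\Alt(Y)$.

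Suppose that it does not map onto $\Alt(Y)\times\Alt(Y')$. Its image is then the graph of an isomorphism, which is induced by a unique bijection $Y\to Y'$. As $P_n$ normalizes the image, this bijection is $P_n$-equivariant. That contradicts transitivity on $Y\times Y'$. Finally, a subgroup of a product of non-abelian simple groups that surjects onto every pair of factors is the whole product.
\end{proof}

\begin{cor}\label{cor:semisimple}
Every $G\in\G(d,r)$ with trivial solvable radical satisfies $\Cl_m$ for a bounded $m$.
\end{cor}
\begin{proof}
Write $G=\prod S_i$. Let $T$ be a long generating word, and lift it to $\widetilde G$. By Fact~\ref{fact:cov}, there is a word $T^*=UX$ for $\widetilde G$ with the same type and value, where $U$ is non-empty, closed and of bounded length, and $X$ is generating.

Let $K_i$ and $K_i^*$ be the kernels of the maps $F_n\to S_i$ defined by $T$ and $T^*$. The $K_i$ are distinct, and so are the $K_i^*$. The proof above shows that $K_i$ and $K_i^*$ lie in the same orbit. An orbit with quotient $S$ contains at most $|S|^d$ of the $K_i$, because $G$ has at most $|S|^d$ homomorphisms to $S$. By Theorem~\ref{thm:alt}, some pure braid maps every $K_i$ to $K_i^*$. So $T$ is equivalent to a word whose values are those of $T^*$ in $G$, up to an automorphism of $G$. This word has the required form.
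\end{proof}

\section{The solvable radical}\label{sec:rad}

\subsection{Overview}
We now descend a chief series of the radical with constants that never increase. With $f$ as in \eqref{eq:support}, set
\[
\lambda=\max\big((d+7)f,\ (d+1)\kappa_0\big),\qquad\kappa=11\lambda,\qquad h=\kappa+3.
\]
A word is \emph{rich} if it is a concatenation of $11$ generating blocks of length at least $\lambda$. An \emph{atom} is a closed generating word of length $\kappa$. We will show that every long generating word is equivalent to a prescribed sequence of atoms followed by a rich word. The atoms are used to correct errors, and the rich word absorbs them.

\subsection{Absorption}
For a word $J$ and $\mathbf s\in A^{|J|}$, let $J^{\mathbf s}$ be obtained by conjugating each letter by the corresponding entry of $\mathbf s$.

\begin{lem}\label{lem:absorb}
Let $A$ be a non-central abelian minimal normal subgroup of $G\in\G(d,r)$. Let $E\to A$ be a finite central extension whose commutator pairing $A\times A\to[E,E]$ is $G$-invariant. Let $J=J_1\cdots J_{11}$ be rich modulo $A$. Suppose given maps $\varphi_i\colon A^{|J_i|}\to E$ that induce surjective homomorphisms to $E/[E,E]$. Then every $e\in E$ can be written as $\varphi_1(\mathbf s_1)\cdots\varphi_{11}(\mathbf s_{11})$ with every $J_i^{\mathbf s_i}$ generating.
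\end{lem}
\begin{proof}
Put $E'=[E,E]$ and $K=\ker(E\to A)$. A character of $E'$ is determined by the invariant bicharacter that it induces on $A$. As $A$ is irreducible, this bicharacter is determined by its restriction to $\{a\}\times A$ for one $a\neq1$. Hence $|E'|\leq|A|$.

Let $\pi$ be a non-linear irreducible representation of $E$. Its bicharacter is non-trivial, and thus non-degenerate. So the character of $\pi$ vanishes outside $K$, and $\dim\pi=|A|^{1/2}$.

Let $\mu$ be a probability measure on $E$ that is uniform modulo $E'$. Then $\hat\mu$ vanishes at non-trivial linear characters, and $\|\mu\|_2^2\leq|E'|/|E|$. For non-linear $\pi$,
\[
\|\hat\mu(\pi)\|_{HS}^2=\sum_{x,y}\mu(x)\mu(y)\Tr\pi(xy^{-1})\leq\frac{\dim\pi}{|A|}=|A|^{-1/2}.
\]
Take ten such measures. Use Fourier inversion, with Plancherel's formula for two factors and the last bound for the other eight. For every $x\in E$ we get
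\begin{equation}\label{eq:mix}
\big|\,|E|\,(\mu_1*\dots*\mu_{10})(x)-1\big|\leq|E'|\,|A|^{-2}\leq1/2.
\end{equation}

Choose the $\mathbf s_i$ uniformly and independently. If $J_i^{\mathbf s_i}$ is not generating, its values lie in a complement to $A$. There are at most $|A|^d$ complements. A letter with value $g$ falls into a given one with probability at most $1/|[A,g]|$. By \eqref{eq:support}, the block fails to generate with probability at most $|A|^{d-\lambda/f}\leq2^{-7}$.

By \eqref{eq:mix}, the product of the $\varphi_i(\mathbf s_i)$ equals $e$ with probability at least $1/(2|E|)$. Conditioning on $\mathbf s_i$ and applying \eqref{eq:mix} to the other ten blocks, the probability that it equals $e$ while block $i$ fails is at most $2^{-7}\cdot3/(2|E|)$. Since $33<2^7$, there is a solution in which no block fails.
\end{proof}

We record an elementary fact. For a word with values $g_1,\dots,g_k$, put $y_j=g_1\cdots g_{j-1}$. Then the elements $g_j^{y_j^{-1}}$, with $j$ ranging over a block, generate a conjugate of the subgroup generated by that block.

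\begin{prop}\label{prop:cov}
Let $G\in\G(d,r)$. For every type of length at least $\kappa$ and every $b\in G$, there is a rich word of this type with value $b$. In particular $G$ satisfies $\Cov_\kappa$.
\end{prop}
\begin{proof}
We argue by induction on $|G/Z|$, where $Z=Z(G)$. If the radical is central, apply the consequence of Fact~\ref{fact:cov} to each of $11$ blocks. Otherwise let $A/Z$ be an abelian minimal normal subgroup of $G/Z$. It is not central, because $G$ is perfect. Put $E=[A,G]$. Then $EZ=A$ and $[E,G]=E$.

The group $G/E$ has a smaller central quotient than $G$. So there is a word $J$ of the given type that is rich modulo $E$, with $\partial J\equiv b$ modulo $E$. Conjugating its letters by $s_j\in E$ multiplies its value on the left by
\[
\prod_j\theta\big((s_j,g_j)^{y_j^{-1}}\big).
\]
This product depends only on the images of the $s_j$ in $A/Z$. Let $\varphi_i$ be the part of it that corresponds to the $i$th block. Modulo $[E,E]$ it is a homomorphism, and it is onto because the block generates $G/E$ and $[E,G]=E$. The commutator pairing of $E$ takes values in $Z$, so it is invariant. Lemma~\ref{lem:absorb}, applied to $G/Z$ and $E\to A/Z$, gives the required word.
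\end{proof}

\subsection{Correcting letters outside a window}

\begin{lem}\label{lem:window}
Let $A$ be a non-central abelian minimal normal subgroup of $G\in\G(d,r)$. Let $T$ be a generating word with a block $W=U_1\cdots U_h$, where each $U_i$ is an atom modulo $A$. Let $T'$ have the same reduction as $T$. Then $T$ is equivalent to a word that has this same reduction and agrees with $T'$ outside $W$.
\end{lem}
\begin{proof}
We first arrange, without changing the reduction of $T$, that $W\sim HZ$ with $1\neq\partial H\in A$ and $Z$ generating modulo $A$. This is immediate if $U_1$ or $U_2$ is not closed in $G$. Suppose that both are closed.

If the letters outside $U_1$ do not generate $G$, they generate a complement to $A$. This complement is a maximal subgroup, it equals $\gen{U_3}$, and it does not contain $\gen{U_1}$. In that case the letters outside $U_2$ generate $G$. So, after exchanging the two names if necessary, Lemma~\ref{lem:closed} lets us replace $U_1$ by $U_1^s$ for any $s\in A$.

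Let $p$ be the last letter of $U_1$. By Lemma~\ref{lem:ample} in $G/A$, we have $U_3\cdots U_h\sim BY$, with $\partial B\equiv(\partial p)^{-1}$ and $Y$ generating modulo $A$. Placing $U_1^s$ just before $B$ creates the block $H=p^sB$, whose value lies in $A$. By \eqref{eq:support}, this value is non-trivial for some $s$. Bring $H$ to the front of $W$, keeping the other letters unchanged.

Now let $a=\partial H$. Let $q$ be a letter to the right of $H$, separated from it by a block $Y$. Put $y=\partial Y$ and $z=\partial q$. By \eqref{eq:moves},
\[
H\,Y\,q\sim H^{yzy^{-1}}\,Y\,q^{a^{yz}}.
\]
We say that $H$ \emph{circles} $q$. There is a symmetric move for letters on the left. Circling changes the reduction of no letter outside $H$.

As $q$ runs over $Z$, the elements $yzy^{-1}$ generate $G$ modulo $A$. So by circling letters of $Z$ we can replace $H$ by $H^g$, with $g$ in any prescribed coset of $A$. Since $A$ is abelian, the value of $H$ can thus be made any conjugate of $a$. Circling a letter $q$ outside $W$ then conjugates $q$ by any prescribed conjugate of $a$, or of $a^{-1}$ if $q$ is on the left. These conjugates generate $A$. By repeating the process, we turn each letter outside $W$ into the corresponding letter of $T'$.

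Finally, circle letters of $Z$ to restore the reduction of $H$. Then undo, inside $W$, the moves that led from $W$ to $HZ$.
\end{proof}

\subsection{The induction}
A \emph{model} is a word $V=V_1V_2V_3$ in which each $V_i$ is a concatenation of $h+2\kappa+1$ atoms. By Proposition~\ref{prop:cov}, there are models of every type of the right length.

\begin{prop}\label{prop:induction}
There is a bounded $m$ with the following property. Let $G\in\G(d,r)$, let $T$ be a generating word with $|T|\geq m$, and let $V$ be a model whose type is that of the first $|V|$ letters of $T$. Then $T\sim VJ$ for some rich word $J$. In particular $G$ satisfies $\Cl_m$.
\end{prop}
\begin{proof}
Suppose first that the radical is trivial. Lift $T$ and $V$ to $\widetilde G$, using the alphabet of pairs formed by a letter and a lift of its value. By Proposition~\ref{prop:cov}, there is a rich $J$ such that $VJ$ has the same type and value as $T$ in $\widetilde G$. Then $T\sim VJ$ by Corollary~\ref{cor:semisimple} and Proposition~\ref{prop:criterion}, provided $|T|\geq m$ for a bounded $m$.

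We keep this $m$ and argue by induction on $|G|$. Let $A$ be a minimal normal subgroup contained in the radical. By induction we may assume that $T=P_1P_2P_3J$, where $P_i$ and $V_i$ have the same reduction and $J$ is rich modulo $A$.

\smallskip\noindent\emph{Case 1: $A$ is central.}
Then $J$ is rich, and the letters of $P_i$ have the same values as those of $V_i$. Let $\W$ be the set of ample words. It satisfies (W1) by Lemma~\ref{lem:ample}. It satisfies (W2) because conjugation by $A$ does not change values.

Here $\theta$ is trivial, so $E$ is abelian. By (R2), the map $\beta\mapsto M_{s,\beta}$ is a homomorphism. Since $G$ is perfect, $E$ is trivial. The triple $(V_1,V_2,V_3J)$ is obtained from $(P_1,P_2,P_3J)$ by virtual moves on single letters. Hence $T\sim VJ$.

\smallskip\noindent\emph{Case 2: $A$ is not central.}
Let $\W$ be the set of generating words whose reduction is equivalent to a word that starts with the reduction of a conjugate of some $V_i$. Property (W2) is clear. For (W1), apply Lemma~\ref{lem:window} with the first $h$ atoms as the window. It turns the next $2\kappa+1$ blocks into atoms of $G$, so every word of $\W$ is ample.

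Apply Lemma~\ref{lem:window} to $T$, with the window at the start of $P_2$. We may then assume that $P_1=V_1$, that $P_3=V_3$, and that $P_2$ agrees with $V_2$ outside the window. Put
\[
x=[V_1,P_2,V_3J],\qquad x_0=[V_1,V_2,V_3J].
\]
Changing the letters of the window one at a time shows that $x=ex_0$ for some $e\in E$. The orbit $Ex_0$ is finite. Let $\bar E$ be the permutation group that $E$ induces on it. Then $\theta\colon\bar E\to A$ is a central extension.

\emph{The commutator pairing is invariant.} Let $k=\prod M_{u_j}$ lie in $\ker\theta$, and let $k'=\prod M_{u_j^g}$ with $g\in G$. Perform the moves of $k$ in the first entry. This gives $kx_0=[P,V_2,V_3J]$ with $P$ closed. Conjugating the sequence of moves by $g$ gives
\[
k'[V_1^g,V_2,V_3J]=[P^g,V_2,V_3J].
\]
By Lemma~\ref{lem:closed}, this says that $k'x_0=kx_0$. Both elements are central, so $k=k'$ in $\bar E$. Taking for $k$ a commutator proves invariance.

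\emph{The maps $\varphi_i$.} Let $g_j$ be the value of the $j$th letter of $J$, and let $y_j$ be the value of the letters of $VJ$ before it. Conjugate the letters of $J$ from right to left. By Proposition~\ref{prop:virtual},
\[
[V_1,V_2,V_3J^{\mathbf s}]=\prod_jM_{(s_j,g_j)^{y_j^{-1}}}\;x_0=\varphi_1(\mathbf s_1)\cdots\varphi_{11}(\mathbf s_{11})\,x_0,
\]
where $\varphi_i$ collects the factors coming from the $i$th block of $J$.

We compute in the abelianization of $\bar E$. For $s,t\in A$, the element $M_{s,\beta^t}=M_{(s,\beta)^t}$ equals $M_{s,\beta}$ there, by \eqref{eq:crossed}. So (R1) shows that $s\mapsto M_{s,\beta}$ is a homomorphism. Call its image $I_\beta$. By (R2), we have $I_{\gamma\beta}\subset I_\beta+I_\gamma$. Taking $\gamma=\beta^t\beta^{-1}$ in (R2) gives $I_\gamma=0$. These elements $\gamma$ generate $[A,G]=A$, so $I_\gamma=0$ for all $\gamma\in A$.

It follows that $\varphi_i$ induces a homomorphism. The set of $\beta$ for which $I_\beta$ lies in its image is a subgroup of $G$. This subgroup contains $A$ and the elements $g_j^{y_j^{-1}}$ of the $i$th block, so it is $G$. Hence the homomorphism is surjective.

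Lemma~\ref{lem:absorb} now provides $\mathbf s$ such that $J^{\mathbf s}$ is rich and $[V_1,V_2,V_3J^{\mathbf s}]=ex_0=x$. Therefore $T\sim VJ^{\mathbf s}$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Overview}
Theorem~\ref{A} follows by applying the previous sections to $\widetilde G$. Theorems~\ref{B} and~\ref{D} are its special cases for congruence quotients and for affine groups.

\subsection{Classification of orbits}

\begin{thm}\label{thm:main}
Let $G\in\G(d,r)$ with $H_2(G)=0$. For every type of length at least $N(d,r)$ and every $b\in G$, the generating words of this type with value $b$ form exactly one equivalence class.
\end{thm}
\begin{proof}
The group $G$ satisfies $\Cov_\kappa$ by Proposition~\ref{prop:cov}. The group $G/Z(G)$ satisfies $\Cl_m$ by Proposition~\ref{prop:induction}. Apply Proposition~\ref{prop:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
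The group $\widetilde G$ belongs to $\G(d,r)$, and the classes $\widetilde C_i$ are admissible. Two surjections with the same lifting invariant lift to generating words of type $(\widetilde C_1,\dots,\widetilde C_n)$ with the same value. By Theorem~\ref{thm:main}, these words differ by a pure braid. The same theorem shows that every element of $H_2(G)$ occurs as a value.
\end{proof}

\subsection{Strong approximation}\label{sec:sa}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $R/I$ be a finite ring. The kernel of $\SL_k(R/I)\to\prod_{\mathfrak m\supset I}\PSL_k(R/\mathfrak m)$ is solvable. If $k\geq3$, the group $\SL_k(R/I)$ is perfect and the factors are simple. It is generated by the elementary matrices whose non-diagonal entry is $1$ or one of the $t$ generators of $R$. So it belongs to $\G(k^2(t+1),k-1)$. A class is admissible when it is non-scalar modulo every $\mathfrak m$. This proves (3).

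The same argument applies to $\SL_k(\Z/M)$ for all $k\geq2$ when $M$ is prime to $6$. In this case the Schur multiplier vanishes; see \cite{Be} for $k=2$ and \cite{DS,KS} for $k\geq3$. This proves (1).

For (2), let $P$ consist of $2$, $3$, the primes modulo which some $\rho(c_i)$ is scalar, and the primes at which the image of $\rho$ is not dense in $\SL_k\Z_p$. This set is finite by \cite{MVW}. Let $M$ have no prime factor in $P$. The factors of $\SL_k(\Z/M)$ attached to different primes have no common non-trivial quotient. So every point of the product in (2) reduces to an element of $\Epi_C(\Sigma,\SL_k(\Z/M))$. By (1), this element lies in the orbit of the reduction of $\rho$.
\end{proof}

\subsection{Finite orbits in homology}\label{sec:hom}

\begin{proof}[Proof of Theorem~\ref{D}]
Let $\kappa$ and $f$ be the constants for $\G(d+1,r)$, and assume that $n\geq N(d+1,r)$ and $n\geq\kappa+3f$. Suppose that a line in $H^1(\pi_1\Sigma,V)$ is fixed by a subgroup $\Gamma$ of finite index in the stabilizer of $\rho$. This is an algebraic condition, so we may assume that $V$ and the line are defined over a number field.

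Reduce modulo a prime above a large, completely split prime $\ell$. We get a non-trivial irreducible $\mathbb F_\ell[G]$-module $V_\ell$ and a non-zero class in $H^1(\pi_1\Sigma,V_\ell)$ whose line is fixed by $\Gamma$. Since $H^1(G,V_\ell)=0$, this class defines a surjection onto $V_\ell\rtimes G\in\G(d+1,r)$. Its peripheral monodromies are admissible, and its orbit has $O(\ell)$ elements.

On the other hand, Theorem~\ref{thm:main} and Proposition~\ref{prop:cov} show that the first $n-\kappa$ peripheral monodromies can be prescribed freely in their classes along the orbit. Each class has at least $|V_\ell|^{1/f}$ elements, by \eqref{eq:support}. So the orbit has at least
\[
|V_\ell|^{(n-\kappa)/f}\big/|V_\ell\rtimes G|\geq\ell^2/|G|
\]
elements. This is a contradiction when $\ell$ is large.

The complex first cohomology of the closed cover embeds equivariantly in $\bigoplus_{V\neq1}V^*\otimes H^1(\pi_1\Sigma,V)$. The last assertion follows by Poincar\'e duality.
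\end{proof}

\begin{thebibliography}{BGGT}

\bibitem[AG]{AG} N.~Avni and S.~Garion, \emph{Connectivity of the product replacement graph of simple groups of bounded Lie rank}, J. Algebra \textbf{320} (2008).

\bibitem[Be]{Be} F.~R.~Beyl, \emph{The Schur multiplicator of $SL(2,\mathbb Z/m\mathbb Z)$ and the congruence subgroup property}, Math. Z. \textbf{191} (1986).

\bibitem[BGS]{BGS} J.~Bourgain, A.~Gamburd and P.~Sarnak, \emph{Markoff triples and strong approximation}, C. R. Math. Acad. Sci. Paris \textbf{354} (2016).

\bibitem[BGGT]{BGGT} E.~Breuillard, B.~Green, R.~Guralnick and T.~Tao, \emph{Expansion in finite simple groups of Lie type}, J. Eur. Math. Soc. \textbf{17} (2015).

\bibitem[BGT]{BGT} E.~Breuillard, B.~Green and T.~Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem[BM]{BM} S.~Bronstein and A.~Maret, \emph{Tykhyy's conjecture on finite mapping class group orbits}, arXiv:2409.04379.

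\bibitem[BL]{BL} R.~Brown and J.-L.~Loday, \emph{Van Kampen theorems for diagrams of spaces}, Topology \textbf{26} (1987).

\bibitem[Ca]{Cam} P.~J.~Cameron, \emph{Finite permutation groups and finite simple groups}, Bull. London Math. Soc. \textbf{13} (1981).

\bibitem[Ch1]{Ch1} W.~Y.~Chen, \emph{Nonabelian level structures, Nielsen equivalence, and Markoff triples}, Ann. of Math. \textbf{199} (2024).

\bibitem[Ch2]{Ch2} W.~Y.~Chen, \emph{Stable reduction and large Nielsen orbits on generalized Markoff surfaces}, arXiv:2610.16407.

\bibitem[CM]{CM} G.~Cousin and D.~Moussard, \emph{Finite braid group orbits in $\mathrm{Aff}(\mathbb C)$-character varieties of the punctured sphere}, arXiv:1604.04234.

\bibitem[DS]{DS} R.~K.~Dennis and M.~R.~Stein, \emph{The functor $K_2$: a survey of computations and problems}, Lecture Notes in Math. \textbf{342} (1973).

\bibitem[DT]{DT} N.~Dunfield and W.~Thurston, \emph{Finite covers of random 3-manifolds}, Invent. Math. \textbf{166} (2006).

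\bibitem[FV]{FV} M.~Fried and H.~V\"olklein, \emph{The inverse Galois problem and rational points on moduli spaces}, Math. Ann. \textbf{290} (1991).

\bibitem[GS]{GS} N.~Gordeev and J.~Saxl, \emph{Products of conjugacy classes in Chevalley groups I. Extended covering numbers}, Israel J. Math. \textbf{130} (2002).

\bibitem[KS]{KS} W.~van der Kallen and M.~R.~Stein, \emph{On the Schur multipliers of Steinberg and Chevalley groups over commutative rings}, Math. Z. \textbf{155} (1977).

\bibitem[KN]{KN} N.~Kingsbury-Neuschotz, \emph{Strong approximation for the relative character variety of the four-times punctured sphere}, arXiv:2603.04096.

\bibitem[LLL]{LLL} Y.~H.~J.~Lam, A.~Landesman and D.~Litt, \emph{Finite braid group orbits on $SL_2$-character varieties}, arXiv:2308.01376.

\bibitem[LL]{LL} A.~Landesman and D.~Litt, \emph{Canonical representations of surface groups}, Ann. of Math. \textbf{199} (2024).

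\bibitem[LP]{LP} M.~Larsen and R.~Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem[LT]{LT} O.~Lisovyy and Y.~Tykhyy, \emph{Algebraic solutions of the sixth Painlev\'e equation}, J. Geom. Phys. \textbf{85} (2014).

\bibitem[MVW]{MVW} C.~Matthews, L.~Vaserstein and B.~Weisfeiler, \emph{Congruence properties of Zariski-dense subgroups I}, Proc. London Math. Soc. \textbf{48} (1984).

\bibitem[MP]{MP} C.~Meiri and D.~Puder, \emph{The Markoff group of transformations in prime and composite moduli}, Duke Math. J. \textbf{167} (2018).

\bibitem[NP]{NP} N.~Nikolov and L.~Pyber, \emph{Product decompositions of quasirandom groups and a Jordan type theorem}, J. Eur. Math. Soc. \textbf{13} (2011).

\bibitem[NS]{NS} N.~Nikolov and D.~Segal, \emph{Generators and commutators in finite groups; abstract quotients of compact groups}, Invent. Math. \textbf{190} (2012).

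\bibitem[PS]{PS} L.~Pyber and E.~Szab\'o, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem[RV]{RV} D.~Roberts and A.~Venkatesh, \emph{Hurwitz monodromy and full number fields}, Algebra Number Theory \textbf{9} (2015).

\bibitem[Wo]{Wo} M.~M.~Wood, \emph{An algebraic lifting invariant of Ellenberg, Venkatesh, and Westerland}, Res. Math. Sci. \textbf{8} (2021).

\end{thebibliography}

\end{document}
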